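\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

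\title[Hyperk\"ahler Fock models]
{Quantization of Nilpotent Orbits and their Covers:
Hyperk\"ahler Fock Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert space of every irreducible unitary
representation of a linear semisimple Lie group is a space of holomorphic
sections over its associated variety. Up to subexponential factors, its
norm is the Fock norm whose weight is the potential of Kronheimer's
hyperk\"ahler metric. In the classical limit, the degree operator becomes
this potential and the creation operators become Vergne's
Kostant--Sekiguchi diffeomorphism.

In particular, the canonical quantization of every cover $\M$ of a complex
nilpotent orbit completes to a Hilbert space of holomorphic functions on
$\M$, as R.~Brylinski predicted. The hyperk\"ahler metric of $\M$ can be
read off from the reproducing kernel.
\end{abstract}

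\maketitle

{\footnotesize
{\bf Contents}

\S1. Introduction

\S2. The potential

\S3. The classical limit of a unitary representation

\S4. The degree operator and the creation operators

\S5. Norms on the free module

\S6. The Fock norm

\S7. Orbit covers}

\section{Introduction}

Let $G$ be a connected linear real semisimple Lie group, with maximal
compact subgroup $K$ and Cartan decomposition $\g=\kk\oplus\p$. Let $\OO$
be a nilpotent coadjoint orbit. The complexification of $\OO$ carries
Kronheimer's hyperk\"ahler metric \cite{Kr}, which has a canonical
potential $\rho$. Vergne \cite{Ve} used this structure to construct a
diffeomorphism $\Phi$ from $\OO$ onto its Kostant--Sekiguchi partner
$\OO_\theta\subset\p_\C$. It carries $\rho$ to a function $\nu$, and the
KKS form to the K\"ahler form $dd^c\nu$.

Geometric quantization in this polarization predicts that a unitary
representation attached to $\OO$ acts on holomorphic functions on
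$\OO_\theta$, normed with the weight $e^{-2\nu}$, and that the degree
operator quantizes $\rho$. This is the program of Brylinski \cite{Br1}.
The difficulty is that the polarization is invariant only under $K$.

For a cover $\M$ of a nilpotent orbit of a complex group, Brylinski
\cite[\S1]{Br2} lists three expectations. The representation should be a
Hilbert space of holomorphic functions on $\M$. Its $K$-finite part should
be the ring $R(\M)$ of regular functions. Finally, that part should be a
noncommutative model of $R(\M)$. She constructs the model for a family of
double covers. Losev \cite{Lo} has since constructed a canonical model for
every $\M$, and it is unitary by \cite{LMBM,MBM,DMB}.

These results do not estimate the norm. So they do not show that the
completion consists of functions, and they do not involve the metric. To
our knowledge, Fock models have been obtained only in multiplicity-free
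situations where the norms can be computed in closed form, chiefly for
minimal representations \cite{BK,AB,AF,HKMO} and scalar highest weight
modules \cite{Mo}. In this paper we treat all irreducible unitary
representations.

Let $(\pi,\cH)$ be an infinite-dimensional unitary representation of $G$
of finite length, and let $V$ be its space of $K$-finite vectors. Put
$Z_x=-i\pi(x)$ for $x\in\g$. Fix an orthonormal basis $p_1,\dots,p_n$ of
$\p$, with coordinates $z_i$ on $\p_\C$, and put $X_i=Z_{p_i}$.

A \emph{good filtration} is an increasing exhaustive filtration of $V$ by
finite-dimensional $K$-stable spaces $V_t$, $t\in\frac1m\mathbb N$, such
that $X_iV_t\subset V_{t+1}$ and $\gr V$ is finitely generated over
$\C[z_1,\dots,z_n]$. The support $Y$ of $\gr V$ is the associated variety.
Put $d=\dim Y$. We call the filtration \emph{reduced} if $Y$ has pure
dimension $d$ and there is an embedding
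\[
\sigma:\gr V\hookrightarrow R(Y)^{\oplus k}
\]
of $\C[z]$-modules with homogeneous components. Every irreducible $\pi$
has a reduced filtration (Lemma \ref{lem:reduced}).

Let $V^t$ be the orthogonal complement of $V_{t-1/m}$ in $V_t$. This
identifies $V$ with $\gr V$. Let $N$ act by $t$ on $V^t$, and let
$a_i:V^t\to V^{t+1}$ be multiplication by $z_i$. For a reduced filtration
and $\phi\in V^t$ put
\[
[\phi]=\sup\{|\sigma\phi(z)|\ :\ z\in Y,\ \nu(z)\le1\}.
\]
We write $t!=\Gamma(t+1)$. Up to a power of $t$, the number $t!\,[\phi]$
is the Fock norm $\sup_Y|\sigma\phi|e^{-\nu}$. Our first main result is

\begin{mthm}\label{thm:A}
Fix a reduced filtration. For every $\eps>0$ there is a constant $C$ such
that, for all $t$ and all $\phi\in V^t$,
\begin{equation}\label{eq:main}
C^{-1}e^{-\eps t}\,t!\,[\phi]\ \le\ \|\phi\|\ \le\
Ce^{\eps t}\,t!\,[\phi].
\end{equation}
Consequently $\cH$ is a space of holomorphic sections of $\gr V$ over $Y$.
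Every $\phi\in\cH$ satisfies $\sigma\phi=O(e^{(1+\eps)\nu})$, and every
holomorphic section with $\sigma\phi=O(e^{(1-\eps)\nu})$ lies in $\cH$.
\end{mthm}

We prove this in \S5--\S6. The link between $\pi$ and the metric is an
eikonal equation. The Casimir relation says that $Z_p$, for a unit vector
$p\in\p$, has norm at most about $R$ on $K$-types of size $R$. So there
$\pi(\exp sp)$ is almost a polynomial in $Z_p$ of degree $sR$. It follows
that the degree needed to produce a vector localized at $\xi\in\OO$ is at
most a certain distance from $\xi$ to $0$, and this distance is
$\rho(\xi)$. The same equation on $\OO_\theta$ bounds multiplication
operators in the Fock norm. The two bounds match because of the leading
coefficient of the Chebyshev polynomials.

Our second main result settles Brylinski's first expectation.

\begin{mthm}\label{thm:B}
Let $\M$ be a connected cover of a nonzero nilpotent coadjoint orbit of a
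simply-connected complex semisimple group. Let $\E$ be a noncommutative
model of $R(\M)$ with an invariant inner product; the canonical model
always has one. Then the completion of $\E$ is a Hilbert space of
holomorphic functions on $\M$, with the growth properties in
Theorem~\textup{\ref{thm:A}}. It has a reproducing kernel
$\mathcal K=\sum_t\mathcal K_t$, where $\mathcal K_t$ is the kernel of the
functions of degree $t$, and
\begin{equation}\label{eq:kernel}
\nu(z)=\lim_{t\to\infty,\ t\in\mathbb N}
\bigl(t!^2\,\mathcal K_t(z,z)\bigr)^{1/2t}
\end{equation}
uniformly on $\{\nu=1\}$. Moreover $\log\mathcal K(z,z)\sim2\nu(z)$ as
$\nu(z)\to\infty$.
\end{mthm}

Here $\nu$ is, up to a constant factor, the hyperk\"ahler potential of
$\M$. Suppose $R(\M)$ carries a Dixmier product that is positive in the
sense of \cite[\S8.3]{Br2}. Then $\mathcal K_t$ is found by inverting a
finite matrix of constant terms of products. So \emph{the star product
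determines the hyperk\"ahler metric}. Such products are short in the sense
of \cite{BPR,ES}, where shortness is interpreted as an algebraic form of
the hyperk\"ahler structure. Formula \eqref{eq:kernel} makes this precise
for orbit covers.

Our third main result identifies the classical limit of the operators. Let
$\mu$ be the wave front measure of $\pi$. It is a sum of Liouville
measures of real nilpotent orbits (\S3.5).

\begin{mthm}\label{thm:C}
Fix any good filtration and any noncommutative polynomial $P$. As
$t\to\infty$, the normalized trace of the compression to $V_t$ of
\[
P(N/t,\ Z_x/t,\ a_i/t,\ a_i^*/t)
\]
converges to the $\mu$-average over $\{\rho\le1\}$ of
$P\bigl(\rho(\xi),\xi(x),\Phi_i(\xi),\overline{\Phi_i(\xi)}\bigr)$.
\end{mthm}

The results are asymptotic. We do not construct a measure on $Y$ that
gives the norm exactly, and Theorem \ref{thm:C} does not assert
convergence in operator norm. Linearity of $G$ is used only to quote the
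theorem of Schmid and Vilonen \cite{SV}.

Several tools are borrowed. The variational description of $\rho$ is a
form of Donaldson's treatment of Nahm's equations \cite{Do}. Localizing
vectors on coadjoint orbits is the method of Nelson and Venkatesh
\cite{NV}. Chebyshev expansions were used to control propagation by Carne
\cite{Ca}. The two division arguments, in \S5.4 and \S6.2, follow the
patterns of Grauert--Hironaka and of Skoda.

\section{The potential}

We identify $\g^*$ with $\g$ by the Killing form $B$. We use the inner
product $-B(x,\theta y)$ and its Hermitian extension to $\g_\C$. Let
$\cN$, $\cN_\R$ and $\cN_\theta$ be the nilpotent cones of $\g_\C$, $\g$
and $\p_\C$. For $\xi\in\cN_\R$ we have
$|\xi_\kk|=|\xi_\p|=|\xi|/\sqrt2$. The letters $c$ and $C$ denote positive
constants that may change from line to line.

\subsection{Kronheimer's metric}
Let $U$ be the compact adjoint group with Lie algebra $\uu=\kk\oplus i\p$.
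We use the following facts from \cite{Kr,Sw}; see also \cite{Br1}.

Each nilpotent orbit in $\g_\C$ has a $U$-invariant hyperk\"ahler
structure $(I_j,\omega_j)$ with moment maps $\mu_1,\mu_2,\mu_3$ valued in
$\uu$. Here $I_3$ is the given complex structure, $\mu_1+i\mu_2$ is the
inclusion, and $\omega_1+i\omega_2$ is the KKS form. An action of $SO(3)$
commutes with $U$ and rotates these triples. There is a positive
$U\times SO(3)$-invariant function $\rho$ with
$\rho(\lambda e)=|\lambda|\rho(e)$ and $\omega_j=dd^c_j\rho$ for each $j$,
where $d^c=i(\bar\partial-\partial)$. The construction is natural under
automorphisms of $\uu$.

Setting $\rho(0)=0$, we get a function on $\cN$. We define
\[
\nu=2\rho|_{\cN_\theta}.
\]
For $x\in i\uu=i\kk\oplus\p$ put
$\partial_x\rho(e)=\frac d{ds}\rho(\exp(sx)e)|_{s=0}$. Let
$\nabla\rho(e)\in i\uu$ be the corresponding gradient.

\begin{lem}\label{lem:eik}
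We have $|\nabla\rho(e)|=|e|/\sqrt2$. The gradient lies in $\p$ if
$e\in\cN_\R$, and in $i\kk$ if $e\in\cN_\theta$. Moreover
$c|e|\le\rho(e)\le C|e|$ on $\cN$.
\end{lem}

\begin{proof}
The moment map of $dd^c\rho$ is the contraction of $d^c\rho$ with the
action, so $\nabla\rho=\pm i\mu_3$. Since $\mu_1+i\mu_2$ is nilpotent,
$|\mu_1|=|\mu_2|=|e|/\sqrt2$. By rotation $|\mu_3|$ has the same value.
The function $\rho$ is invariant under $-\theta$ and under conjugation
with respect to $\g$, which gives the second claim.

Along the descending gradient line of $\rho$, with unit speed in
$U\backslash G_\C$, we have $\rho'=-|e(s)|/\sqrt2$ and
$|e(s)|\ge e^{-Cs}|e|$. As $\rho$ stays positive, $\rho(e)\ge c|e|$. We
also see that this line comes arbitrarily close to $0$.

A critical point of $|e|$ on an orbit is a minimum, and nilpotent orbits
are conical. So by compactness $|\nabla\log|e||\ge c$ on $\cN\setminus0$.
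Along the unit speed descending line of $\log|e|$ we get
$|e(s)|\le e^{-cs}|e|$, and therefore $\rho(e)\le C|e|+\rho(e(s))$.

It remains to see that $\rho(e(s))\to0$. Since $\rho$ is $U$-invariant and
plurisubharmonic, $g\mapsto\rho(ge)$ is geodesically convex. Given
$\delta>0$, choose $g_0$ with $g_0e=\delta e$. Convexity gives
$\rho(e(s))\le\delta\rho(e)+(s+C_{g_0})|e(s)|$, and the last term tends
to $0$.
\end{proof}

\subsection{The potential as a distance}
A \emph{path} from $z\in\p_\C$ is a solution $z(s)$, $0\le s\le S$, of
$z'=[iy(s),z]$ with $z(0)=z$, where $y(s)$ is piecewise constant in the
unit ball of $\kk$. For a large constant $A$ put
\[
\nu_A(z)=\inf\Bigl(\sqrt2\int_0^S|z(s)|\,ds+A|z(S)|\Bigr),
\]
the infimum being over all paths from $z$. Write $z\cdot z=\sum z_i^2$.

\begin{lem}\label{lem:nuA}
\textup{(a)} The function $\nu_A$ is continuous and $K$-invariant, and
$\nu_A(\lambda z)=|\lambda|\nu_A(z)$. It is at least $c|z|$, with $c$
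independent of $A$, and at least $A|z\cdot z|^{1/2}$.

\textup{(b)} We have $\nu_A=\nu$ on $\cN_\theta$.

\textup{(c)} If $\nu_A(z)\le\sqrt A\,|z|$ and $s$ is small, some path from
$z$ satisfies
\[
\nu_A(z(s))\le\nu_A(z)-\sqrt2\,s(1-Cs)|z|.
\]
\end{lem}

\begin{proof}
Along a path, $z\cdot z$ is constant and $|z(s)|\ge e^{-Cs}|z|$. This
gives the lower bounds. Stopping a path when $|z(s)|$ first reaches
$\delta$ increases its cost by at most $A\delta$. It also bounds the
length of any path of bounded cost. Hence $\nu_A$ is a locally uniform
limit of infima over paths of bounded length, and those infima are
continuous. This proves (a).

By Lemma \ref{lem:eik}, $\nabla\nu$ lies in $i\kk$ and has norm
$\sqrt2|z|$. Also $\nu\le A|z|$ for large $A$. Thus $\nu\le\nu_A$. The
reverse inequality follows by approximating the descending gradient line
of $\nu$ by paths.

For (c), take a path whose cost is within $s^2|z|$ of the infimum. Its
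length is at least $s$, because shorter paths cost at least
$Ae^{-Cs}|z|$. Its initial segment of length $s$ has the required
property.
\end{proof}

The proof of (a) and (b), applied to $G_\C$ acting on $\g_\C$, shows that
$\rho$ is continuous on all of $\cN$.

\subsection{Plurisubharmonic weights}
For a function on $\p_\C$, the symbol $\nabla$ denotes its gradient along
$i\kk$.

\begin{lem}\label{lem:psh}
\textup{(a)} The function $\nu$ is plurisubharmonic on $\cN_\theta$. For
each $\delta>0$ there is a homogeneous vector-valued polynomial $P$, of
some degree $l$ and with $K$-invariant norm, such that
$\bigl||P|^{1/l}-\nu\bigr|\le\delta|z|$ on $\cN_\theta$.

\textup{(b)} For each $\eta>0$ there is a $K$-invariant function $h$ on
$\p_\C$, positive and smooth off $0$, with $h(\lambda z)=|\lambda|h(z)$,
whose Levi form is at least $c_\eta/|z|$, and such that
\[
h\ge(1-\eta)\nu\ \text{ on }\cN_\theta,\qquad
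|\nabla h|\le(1+\eta)\sqrt2\,|z|\ \text{ on }\p_\C .
\]
\end{lem}

\begin{proof}
A holomorphic disc in $\cN_\theta$ lies in a single orbit outside a
discrete set. The restriction of $\nu$ to the disc is continuous and is
subharmonic off that set, hence subharmonic. So $\nu$ is plurisubharmonic
by \cite{FN}. By \cite{Na}, the compact set $\{\nu\le1\}$ is then
polynomially convex. It is circled, so each point outside it is separated
from it by a homogeneous polynomial. Now use compactness, take high
powers, and average the squared moduli over $K$. This gives (a).

Put $h_0=|P|^{1/l}$. For $y\in\kk$, the function
$s\mapsto h_0(e^{isy}z)$ is convex. Comparing its difference quotients
with those of $\nu$ gives
$|\nabla h_0|\le(\sqrt2e^{Cs}+C\delta/s)|z|$ on $\cN_\theta$. So for
suitable $s$ and $\delta$ we have $|\nabla h_0|\le(1+\eta/2)\sqrt2|z|$ on
a conical neighborhood of $\cN_\theta\setminus0$.

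After replacing $P$ by a tensor power, we can choose a $K_\C$-invariant
polynomial map $I$ of degree $l$ with zero set $\cN_\theta$. Put
$h_1=(|P|^2+b|I|^2)^{1/2l}$. Then
$\nabla h_1=(h_0/h_1)^{2l-1}\nabla h_0$. For large $b$ this satisfies the
same bound everywhere. Take $h=h_1+\delta'|z|$ with $\delta'$ small.
\end{proof}

\subsection{The Vergne map}
Define $\Phi:\cN_\R\to\p_\C$ by
\begin{equation}\label{eq:Phi}
\Phi(\xi)=\tfrac12\bigl(\xi_\p-i\nabla\rho(\xi)\bigr).
\end{equation}
This is $\frac i2(\mu_2\pm i\mu_3)$, so $\nu\circ\Phi=\rho$. Vergne's
theorem \cite{Ve,Br1} says that $\Phi$ maps each real orbit $\OO$
diffeomorphically onto its Kostant--Sekiguchi partner $\OO_\theta$. There
are two complex conjugate conventions for the partner, and the choice will
not matter. The KKS form of $\OO$ is the restriction of $\omega_1$. Up to
sign it corresponds to $dd^c\nu$.

If $\dim_\R\OO=2d$, let $\beta_\OO=|\omega^d|/((2\pi)^d\,d!)$ be the
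Liouville measure.

\begin{lem}\label{lem:vol}
We have $\beta_\OO\{\rho\le1\}=\deg(\overline\OO_\theta)/d!$.
\end{lem}

\begin{proof}
Since $\nu$ is continuous, the measure $(dd^c\nu/2\pi)^d$ on
$\overline\OO_\theta$ gives no mass to the boundary of the orbit. By
homogeneity, its mass on $\{\nu\le1\}$ is the Lelong number of the cone
$\overline\OO_\theta$ for the weight $\log\nu$. Since $\log\nu-\log|z|$ is
bounded, this is the degree, by Demailly's comparison theorem
\cite[Ch.~III]{De}.
\end{proof}

\section{The classical limit of a unitary representation}

\subsection{Reduced filtrations}

\begin{lem}\label{lem:reduced}
If $\pi$ is irreducible, then $V$ has a reduced filtration.
\end{lem}

\begin{proof}
Start with a good filtration indexed by integers. Its Rees module $M$ lies
in $V[\hbar^{\pm1}]$, all of whose nonzero finitely generated submodules
have dimension $d+1$. By Gabber's maximality principle \cite{BE}, there is
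a largest finitely generated submodule $M'\supset M$ with
$\dim M'/M\le d-1$. By uniqueness it is graded and $K$-stable. It defines
a good filtration for which $\gr V$ has no nonzero submodule of dimension
less than $d$.

Let $I$ be the ideal of $Y$, and let $M_j\subset\gr V$ be the submodule
killed by $I^j$. Choose $m$ with $M_m=\gr V$. Each $M_{j+1}/M_j$ is killed
by $I$ and embeds in a sum of copies of $\gr V$. So it is torsion-free
over $R(Y)$, and hence embeds in a free module. Now let $V_{k-1+j/m}$ be
the preimage of $M_j$ in $V_k$, and shift the indices to make them
nonnegative.
\end{proof}

For a reduced filtration, let $\Gamma_r$ be the Fr\'echet space of
holomorphic sections of $\gr V$ over $Y\cap\{\nu<r\}$. The map $\sigma$
identifies $\Gamma_r$ with a closed space of vector-valued holomorphic
functions, with the topology of locally uniform convergence \cite{GR}. For
$\phi_t\in V^t$, the components of $\sigma\phi_t$ are homogeneous of
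degree $t+O(1)$. Therefore
\begin{equation}\label{eq:CH}
\textstyle\sum_t\phi_t\text{ converges in }\Gamma_r
\quad\Longleftrightarrow\quad\limsup\,[\phi_t]^{1/t}\le1/r .
\end{equation}
In particular, changing $\sigma$ changes $[\phi]$ only by a factor
$e^{o(t)}$.

\subsection{The size of a $K$-type}
Until the end of \S4, the filtration is any good filtration. Let
$\Omega\ge0$ be the Casimir operator of $K$. In any $(\g,K)$-module, let
$\Pi_R$ be the projection onto the $K$-types with $\Omega\le R^2$. Put
$V(R)=\Pi_RV$.

On a $K$-type, $\Omega^{1/2}$ is the norm of the highest weight up to a
bounded error. Also $\sum X_i^2-\Omega$ is central, and so is bounded on
$V$. Hence, for unit vectors $x\in\g$ and $v\in V(R)$,
\begin{equation}\label{eq:basic}
Z_xv\in V(R+C),\qquad \|Z_xv\|\le\sqrt2R+C,\qquad
\textstyle\sum_i\|X_iv\|^2\le R^2+C.
\end{equation}
Moreover $V_t\subset V(Ct)$ for $t\ge1$.

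Since $X_i$ is symmetric and raises the filtration by $1$, it is a finite
sum
\begin{equation}\label{eq:jacobi}
X_i=\sum_{|\gamma|\le1}X_i^{(\gamma)},\qquad
X_i^{(\gamma)}V^t\subset V^{t+\gamma},
\end{equation}
with $X_i^{(1)}=a_i$ and $X_i^{(-1)}=a_i^*$.

\subsection{The limit space}
Let $R$ tend to infinity along a sequence, and fix a nonprincipal
ultrafilter on that sequence. In the Hilbert ultrapower of $\cH$, let
$\bH$ be the closure of the set of bounded families $(v_R)$ such that
$v_R\in V(CR)$ for some $C$.

By \eqref{eq:basic}, the operators $\bz_x=Z_x/R$ commute on these
families. Moreover $\bH$ is the closure of an increasing union of closed
invariant subspaces on which they are bounded and self-adjoint. Let $E$ be
their joint spectral measure on $\g^*$. The center of $U(\g)$ acts
boundedly on $V$, so $E$ is supported on $\cN_\R$. The operator
$\Omega/R^2$ becomes the function $|\xi_\kk|^2$. Thus
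\[
E\{|\xi_\kk|<r\}\le\Pi_{rR}\le E\{|\xi_\kk|\le r\}.
\]

Let $g\in G$ and $v_R\in V(CR)$. Then
$\|\Omega^k\pi(g)v_R\|=O(R^{2k})$ for every $k$. So $\pi(g)v$ lies in
$\bH$, and the moments of its spectral measure can be computed before
passing to the limit. They are the moments of the $g$-translate of the
compactly supported spectral measure of $v$. Hence
\begin{equation}\label{eq:cov}
\pi(g)E(S)\pi(g)^{-1}=E(gS).
\end{equation}

\subsection{Moving vectors with polynomials}
Fix $0<\eta\le1$. Consider data $(p,s,r)$, where $p\in\p$ is a unit
vector, $r>0$, and $0<s\le c_0\eta$ for a small constant $c_0$. Put
\[
R'=(1+\eta)rR,\qquad l=\lceil(1+\eta)sR'\rceil .
\]
Let $P$ be the Chebyshev series of $x\mapsto e^{isR'x}$ on $[-1,1]$,
truncated in degree $l$. The truncation error is exponentially small in
$R$, since on the Bernstein ellipse with parameter $e^u$ the function is
at most $e^{sR'\sinh u}$. We call
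\[
P(Z_p/R')\,\Pi_{rR}
\]
a \emph{block} of degree $l$. It acts in every $(\g,K)$-module. We choose
$c_0$ so that, for large $R$, the vectors $Z_p^j\Pi_{rR}v$ with $j\le l+1$
involve only $K$-types of size at most $(1+\eta/2)rR$. A \emph{word} is a
product of blocks, and its degree is the sum of their degrees.

\begin{lem}\label{lem:block}
On $\bH$ the block equals $\pi(\exp sp)\,\Pi_{rR}$.
\end{lem}

\begin{proof}
Let $X'$ be the compression of $Z_p$ to $V((1+\eta/2)rR)$. By
\eqref{eq:basic}, $\|X'\|\le R'$ for large $R$. Let $v\in V(rR)$ be a unit
vector. Polynomials of degree at most $l+1$ in $X'$ and in $Z_p$ agree on
$v$.

For $0\le s'\le s$, the vector $e^{is'X'}v$ is exponentially close to a
polynomial of degree $l$ in $X'$ applied to $v$. So
$(Z_p-X')e^{is'X'}v$ is exponentially small. By Duhamel's formula,
$e^{isZ_p}v$ is exponentially close to $e^{isX'}v$, and so to
$P(Z_p/R')v$.
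\end{proof}

\begin{prop}\label{prop:move}
Let $0<\eta\le1$ and let $\Xi\subset\cN_\R$ be compact. There are words
$B_1,\dots,B_Q$, whose data do not depend on $R$, with the following
properties.

\textup{(a)} Each $v\in E(\Xi)\bH$ is a sum $\sum B_qu_q$ with
$u_q\in\Pi_{\eta R}\bH$ and $\|u_q\|\le\|v\|$.

\textup{(b)} Each word has degree at most
$(1+\eta)^2(\max_\Xi\rho)R+O(1)$.

\textup{(c)} A block with data $(p,s,r)$ in one of the words has
$r\ge\eta/3$. For large $R$, this block and those applied before it have
total degree at most $CrR$, where $C$ does not depend on $\eta$.
\end{prop}

\begin{proof}
Let $\xi\in\Xi$. If $|\xi_\kk|<\eta$, use the empty word near $\xi$.
Otherwise follow the descending gradient line of $\rho$ from $\xi$ until
$|\xi_\kk|$ first equals $\eta/2$. By Lemma \ref{lem:eik}, this line stays
in the $G$-orbit of $\xi$, and $\rho$ decreases along it at the rate
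$|\xi_\kk|$.

Approximate the line by a broken one. We get points
$\xi_0,\dots,\xi_J=\xi$ and data $(p_j,s_j,r_j)$ such that
$\xi_j=\exp(s_jp_j)\xi_{j-1}$ and
\[
|(\xi_0)_\kk|<\eta,\qquad r_j>|(\xi_{j-1})_\kk|\ge\eta/3,\qquad
\sum_{i\le j}s_ir_i\le\rho(\xi_j).
\]
There is room for the last inequality because $\rho$ is positive at the
end of the line. The word with these data satisfies (b). It satisfies (c)
because $\rho(\xi_j)\le Cr_j$.

Put $g=\exp(s_Jp_J)\cdots\exp(s_1p_1)$. Suppose the spectral measure of
$v$ is supported close enough to $\xi$. By \eqref{eq:cov}, the vector
$u=\pi(g)^{-1}v$ lies in $\Pi_{\eta R}\bH$. By Lemma \ref{lem:block}, the
word carries $u$ to $v$. Finally, partition $\Xi$ into finitely many small
Borel sets.
\end{proof}

\begin{cor}\label{cor:half}
There are words $B_1,\dots,B_Q$ of degree $O(R)$ such that, for all large
$R$, each $v\in V(R)$ can be written
\begin{equation}\label{eq:half}
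v=\Pi_R\sum B_qu_q,\qquad u_q\in V(R/2),\quad\|u_q\|\le4\|v\|.
\end{equation}
Consequently $V(R)\subset V_{C_0R}$ for $R\ge1$ and some constant $C_0$,
and $\dim V(R)=O(R^d)$.
\end{cor}

\begin{proof}
Take $\Xi=\{|\xi_\kk|\le1\}$ and $\eta=\frac12$. For large $R$, each unit
vector in $V(R)$ is within $\frac12$ of such a sum with $\|u_q\|\le2$.
Otherwise a sequence of exceptions would contradict Proposition
\ref{prop:move}(a). Apply this repeatedly to the error and sum the
geometric series. This gives \eqref{eq:half}. The rest follows by halving
$R$ repeatedly.
\end{proof}

\subsection{The Weyl law}
For $f\in C_c^\infty(\g)$ put
\[
T_f=\int_\g f(x)\,\pi(\exp(x/R))\,dx,\qquad
\hat f(\xi)=\int_\g f(x)e^{i\xi(x)}dx .
\]
Barbasch and Vogan \cite{BV} proved that
$R^{-d}\Tr T_f\to\int\hat f\,d\mu$, where $\mu=\sum m_\OO\beta_\OO$ is a
sum over real nilpotent orbits of dimension $2d$. Schmid and Vilonen
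\cite{SV} proved that $m_\OO$ is the multiplicity of $\gr V$ along the
partner of $\OO$. By Lemma \ref{lem:vol}, this gives
\begin{equation}\label{eq:dim}
\dim V_t\sim\mu\{\rho\le1\}\,t^d=\mu\{\rho\le t\}.
\end{equation}

Let $\mathcal A$ be the algebra of operators on $\bH$ defined by bounded
families $(A_R)$ with $A_R=\Pi_{CR}A_R\Pi_{CR}$ for some $C$. By Corollary
\ref{cor:half}, it has a positive trace
\[
\tau(A)=\lim R^{-d}\Tr A_R .
\]
Polynomial approximation shows that $\psi(\bz)\in\mathcal A$ for
$\psi\in C_c(\cN_\R)$.

\begin{prop}\label{prop:weyl}
We have $\tau(\psi(\bz))=\int\psi\,d\mu$ for $\psi\in C_c(\cN_\R)$.
\end{prop}

\begin{proof}
The left side defines a measure $\mu'$ of polynomial growth. Taylor's
formula shows that $T_f$ acts on $\bH$ as $\hat f(\bz)$. Integration by
parts shows that $(1+\Omega/R^2)^kT_f$ is bounded uniformly in $R$, for
each $k$.

Since $\dim V(R)=O(R^d)$, the contribution to $R^{-d}\Tr T_f$ of the
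$K$-types outside $V(CR)$ tends to $0$ as $C\to\infty$, uniformly in $R$.
Therefore $\int\hat f\,d\mu'=\int\hat f\,d\mu$ for all $f$. The functions
$\hat f$ are dense in the Schwartz space, so $\mu'=\mu$.
\end{proof}

\section{The degree operator and the creation operators}

In this section we prove Theorem \ref{thm:C}. We work in the von Neumann
completion of $(\mathcal A,\tau)$, where $\tau$ is faithful. It contains
the bounded Borel functions of compact support on $\cN_\R$, modulo
$\mu$-null sets.

\subsection{The degree operator}
Let $P_s$ be the projection onto $V_{sR}$. Apply Proposition
\ref{prop:move} with $\eta$ small, and use
$V(\eta R)\subset V_{C_0\eta R}$. We obtain $P_s\ge E\{\rho<s\}$. By
\eqref{eq:dim} and Proposition \ref{prop:weyl}, both sides have the same
trace. So $P_s$ is the indicator function of $\{\rho\le s\}$. This holds
for every $s$, and therefore
\begin{equation}\label{eq:N}
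(N/R)P_s=\rho P_s .
\end{equation}

\subsection{The creation operators}
Put $y_i=i[N,X_i]/R$. The commutator $i[X_i,T_f]$ is again of the form
$T_{f'}$, with $\hat f'=-\partial_{p_i}\hat f$. Use cyclicity of the
trace, then \eqref{eq:N}, and then the $G$-invariance of $\mu$. This gives
\[
\lim R^{-d}\Tr(y_iT_f)=-\int\rho\,\partial_{p_i}\hat f\,d\mu
=\int\hat f\,\partial_{p_i}\rho\,d\mu .
\]
Large $K$-types are negligible here, as in Proposition \ref{prop:weyl}.
Hence $\tau(y_i\psi)=\int\psi\,\partial_{p_i}\rho\,d\mu$ for bounded
$\psi$ of compact support. In other words, $(\partial_{p_i}\rho)P_s$ is
the orthogonal projection of $y_iP_s$ onto the functions in $L^2(\tau)$.

On the other hand $[N,X_i]=\sum\gamma X_i^{(\gamma)}$, and the operators
$X_i^{(\gamma)}P_s$ are mutually orthogonal. By \eqref{eq:jacobi} and
Lemma \ref{lem:eik},
\[
\sum_i\|y_iP_s\|_2^2\le\sum_i\|(X_i/R)P_s\|_2^2
=\int_{\rho\le s}|\xi_\p|^2d\mu=\int_{\rho\le s}|\nabla\rho|^2d\mu .
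\]
So the projection loses no norm, and equality holds throughout. Thus
$y_iP_s=(\partial_{p_i}\rho)P_s$, and $(X_i^{(\gamma)}/R)P_s=0$ for
$|\gamma|<1$. By \eqref{eq:Phi} we get
\[
(a_i/R)P_s=\Phi_iP_s,\qquad(a_i^*/R)P_s=\overline\Phi_iP_s .
\]

Each of our operators maps the range of $P_s$ into that of $P_{s'}$ for
$s'>s$. So these identities can be multiplied together. Taking traces
proves Theorem \ref{thm:C}, since the sequence of values of $R$ was
arbitrary.\qed

\section{Norms on the free module}

From now on the filtration is reduced. Choose $t_0$ so that
$W=\bigoplus_{t\le t_0}V^t$ generates $\gr V$. Put
\[
\F=U(\g)\otimes_{U(\kk)}W,
\]
and let $q:\F\to V$ be the natural surjection. Symmetrization in the $X_i$
identifies $\F$ with the $W$-valued polynomials on $\p_\C$. For
$u\in V^t$ we give $z^\alpha u$ the degree $|\alpha|+t$. Then $\gr q$ is a
surjection of graded $\C[z]$-modules.

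\subsection{Ordering formulas}
For $p\in\p$ let $z_p$ be the linear function $B(z,p)$.

\begin{lem}\label{lem:order}
\textup{(a)} For $p\in\p$ there are convergent power series $\alpha_i$ and
$\beta$, valued in $\C$ and $\operatorname{End}W$ and vanishing at $0$,
such that
\[
Z_pf=z_pf+\sum_iz_i\,\alpha_i(\partial)f+\beta(\partial)f .
\]
\textup{(b)} For $f\in\F$ there are finitely many convergent $W$-valued
power series $c_\alpha$, vanishing at $0$ and with
$\deg z^\alpha c_\alpha\le\deg f$, such that for every scalar polynomial
$g$,
\[
g(X)f=gf+\sum_\alpha z^\alpha c_\alpha(\partial)g .
\]
Here $g(X)$ denotes the symmetrization of $g$.
\end{lem}

\begin{proof}
It suffices to check these on the generating series $\exp(y)$, $y\in\p$,
which corresponds to $e^{iz_y}$. Near the identity, each element of $G$ is
$\exp(y')\exp(\kappa)$, where $y'\in\p$ and $\kappa\in\kk$ depend
analytically on the element. It sends $1\otimes u$ to
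$e^{iz_{y'}}\exp(\kappa)u$.

For (a), apply this to $\exp(sp)\exp(y)$ and differentiate at $s=0$. For
(b), apply it to $\exp(y)\exp(x)$ with $x\in\p$, and take derivatives in
$x$ at $0$. In both cases the constant terms are found by setting $y=0$.
\end{proof}

\subsection{A first bound for lifts}
A \emph{weight} is a $K$-invariant Lipschitz function $w$ on $\p_\C$ with
$w(\lambda z)=|\lambda|w(z)$ and $w\ge c|z|$. For $L\ge1$ put
\[
\|f\|_L=\sup_z|f(z)|e^{-w(z)/L}.
\]
We record four elementary facts. The constants depend on $w$.

\begin{enumerate}
\item[(i)] If $\deg f\le k$, then $w\le Lk$ at a point where the supremum
is attained. Indeed
$\max_\vartheta|f(\lambda e^{i\vartheta}z)|\ge\lambda^k|f(z)|$ for
$0<\lambda<1$. Hence $\|z_if\|_L\le CL(k+1)\|f\|_L$.
\item[(ii)] Cauchy's estimate on discs of radius $L$ gives
$\|\partial_i\|\le C/L$. So for large $L$, Lemma \ref{lem:order}(a) gives
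$\|Z_pf-z_pf\|_L\le C(k+1)\|f\|_L$.
\item[(iii)] The norm of $\Pi_R$ is bounded by a power of $R$, since
$\Pi_R$ is given by integration against characters of $K$.
\item[(iv)] Suppose $Z_p/R'$ has norm at most $b$ on all the vectors
reached in applying a block of degree $l$. Then the block has norm at most
$(2b+1)^l$ times a power of $R$. This follows from the Chebyshev recursion
$T_{j+1}=2xT_j-T_{j-1}$.
\end{enumerate}

\begin{lem}\label{lem:crude}
After enlarging $C_0$, each $v\in V(R)$ with $R\ge1$ has a lift $f\in\F$
of degree at most $C_0R$ such that $\|f\|_L\le(CL)^{C_0R}\|v\|$ for every
weight and every $L\ge1$.
\end{lem}

\begin{proof}
First take $w=|z|$ and a fixed large $L=L_1$. Lift $v$ recursively by
means of \eqref{eq:half}. The degree is $O(R)$. By (i)--(iv), the step
from $R/2$ to $R$ multiplies norms by at most $e^{CR}$. So the lift has
norm at most $e^{CR}\|v\|$. Passing to another weight and another $L$
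costs at most $(CL)^{\deg f}$, by the inequality in (i).
\end{proof}

\subsection{The norm of $Z_p$}
The next lemma is where the metric enters on the holomorphic side. The
factor $\frac12$ in it will cancel the factor $2$ in (iv).

\begin{lem}\label{lem:sharp}
Given $\eps>0$ and $C_1\ge1$, there is a weight $w$ with $w\le(1+\eps)\nu$
on $Y$ and with the following property. For large $L$ and $R$, for each
unit vector $p\in\p$, and for each $f\in\Pi_R\F$ of degree at most $C_1R$,
\[
\|Z_pf\|_L\le(1+\eps)\,\frac{LR}2\,\|f\|_L .
\]
\end{lem}

\begin{proof}
Choose $A$ large with $\sqrt A\ge10C_1$. Then choose $s$ small, and then
$\delta$ much smaller than $s$. Let $w$ be a weight with
$|w-\nu_A|\le\delta|z|$. Put $F=z_pf$, and let $z$ be a point where
$|F|e^{-w/L}$ is largest. By (ii), it suffices to show that
$|z_p|\le(1+\eps/2)LR/2$ at this point.

By (i), $w(z)\le L(C_1R+1)$. If $\nu_A(z)>\sqrt A|z|$, this gives
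$|z|\le LR/2$ and we are done.

Suppose instead that $\nu_A(z)\le\sqrt A|z|$, and take the path in Lemma
\ref{lem:nuA}(c). Then
\[
w(z(s))\le w(z)-\sqrt2\,s\,(1-Cs-C\delta/s)\,|z| .
\]
For a unit vector $y\in\kk$ and any $z'$, the function
$u\mapsto F(e^{uy}z')$ is an exponential sum with real frequencies of size
at most $R+C$. So on the line $\operatorname{Im}u=\pm s'$ it is bounded by
$e^{s'(R+C)}$ times its supremum on the real line. Applying this to each
segment of the path gives
\[
|F(z)|\le e^{s(R+C)}\max_{k\in K}|F(kz(s))| .
\]
Since $z$ is a maximum point and $w$ is $K$-invariant, we conclude that
\[
\sqrt2\,(1-Cs-C\delta/s)\,|z|\le L(R+C).
\]
Finally, $|z\cdot z|\le|z|^2/A$ by Lemma \ref{lem:nuA}(a). Because $p$ is
real, $|z_p|^2\le\frac12(|z|^2+|z\cdot z|)$. These inequalities give the
bound.
\end{proof}

\subsection{Division}
A lift may have larger degree than the vector it represents. Its norm
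still controls the symbol of that vector.

\begin{lem}\label{lem:div}
Let $0<\eps\le1$ and $C_2\ge1$, and let $w$ be a weight with
$w\le(1+\eps)\nu$ on $Y$. For large $L$, and then for large $t$, the
following holds. If $\deg f\le C_2t$ and $q(f)\in V_t$, then the component
$\phi$ of $q(f)$ in $V^t$ satisfies
\[
t!\,[\phi]\le e^{4\eps t}L^{-t}\|f\|_L .
\]
\end{lem}

\begin{proof}
Fix a point of $Y$ with $\nu=1$. Choose linear coordinates $\zeta_i$ in
which it is $(1,0,\dots,0)$, and a homogeneous basis $u_j$ of $W$. Order
the monomials $\zeta^\alpha u_j$ first by $j$ and then by the graded
reverse lexicographic order. Since $\gr q$ is onto, we can choose
$f_1,\dots,f_k\in\ker q$ whose top degree parts form a Gr\"obner basis of
$\ker\gr q$.

For positive numbers $r_i$, $s_j$ and $T$, put
\[
\Bigl|\sum c_{\alpha j}\zeta^\alpha u_j\Bigr|_T
=\sum|c_{\alpha j}|\,r^\alpha s_j\,T^{|\alpha|+\deg u_j}.
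\]
Take $r_1=1+\eps/2$. Choose $r_2,\dots,r_n$ successively, each
sufficiently small, and then choose the $s_j$ successively. We can arrange
that in the top degree part of each $f_i$, the nonleading terms have total
norm at most $\frac14$ that of the leading term. We can also arrange that
$w\le1+3\eps$ on the polydisc $D=\{|\zeta_i|\le r_i\}$.

Put $T=Lt$. In degrees at most $C_2t$, the derivatives have norm $O(1/L)$
for $|\cdot|_T$. Consider a monomial of such a degree which is
$\zeta^\alpha$ times the leading monomial of some $f_i$. Apply Lemma
\ref{lem:order}(b) to $f_i$ with $g=\zeta^\alpha$. It shows that, for
large $L$, the monomial is congruent modulo $\ker q$ to an element of no
larger degree and of at most half the norm. Here the lower degree terms of
$f_i$ contribute a relative error $O(T^{-1/m})$.

Iterate this replacement. The process converges to a combination $f'$ of
standard monomials with $q(f')=q(f)$ and $|f'|_T\le|f|_T$. The standard
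monomials give a basis of $\gr V$. So $\deg f'\le t$, and the degree $t$
part of $f'$ represents $\phi$. Therefore, on $Y\cap D$,
\[
|\sigma\phi|\le CT^{-t}|f|_T\le T^{-t+C}\sup_{TD}|f|
\le(Lt)^{-t+C}e^{(1+3\eps)t}\|f\|_L .
\]
The middle inequality is Cauchy's estimate. Finitely many such polydiscs
cover $Y\cap\{\nu\le1\}$, and Stirling's formula finishes the proof.
\end{proof}

\section{The Fock norm}

In this section we prove Theorem \ref{thm:A}.

\subsection{The lower bound}
The results of \S3 and \S5 give efficient lifts for a subspace of $V_t$ of
almost full dimension. We show that a single vector violating the lower
bound would generate too many other violations.

Suppose the lower bound in \eqref{eq:main} fails. Then there are
$0<\delta\le1$ and unit vectors $\phi\in V^t$, for a sequence
$t\to\infty$, such that $t!\,[\phi]\ge e^{\delta t}$.

\emph{Step 1: the multiples of $\phi$.}
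Choose a linear map $\varpi:\p_\C\to\C^d$ that is finite on $Y$. Since $Y$
has pure dimension, it is a branched covering of $\C^d$. Let $z_t$ be a
point where $[\phi]$ is attained. We may assume that $z_t$ converges. The
limit has a neighborhood $Y'$ in $Y$ which is proper over a ball and on
which $\nu\le e^{\delta/8}$. On that ball, the function
\[
x\mapsto\max\{\log|\sigma\phi(z)|:z\in Y',\ \varpi z=x\}
\]
is plurisubharmonic.

Let $g$ be a homogeneous polynomial on $\C^d$ of degree $j\le t$. Let
$|g|$ be the sum of the moduli of its coefficients, and put
$\psi=g(\varpi a)\phi\in V^{t+j}$. Consider a torus of small fixed radius
centered at $\varpi z_t$. By Mahler's inequality, the mean of $\log|g(x)|$
over this torus is at least $\log|g|-C(j+1)$. The mean of the function
above is at least $\log[\phi]$. So at some point of $Y'$ we have
$|\sigma\psi|\ge e^{-C(j+1)}|g|\,[\phi]$. By homogeneity,
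\[
[\psi]\ge e^{-C(j+1)-\delta t/4}\,|g|\,[\phi].
\]
Also $\|\psi\|\le(Ct)^j|g|$ by \eqref{eq:basic}. Hence, if $\kappa>0$ is
small and $j\le\kappa t$, we have $\psi\ne0$ for $g\neq0$, and
\begin{equation}\label{eq:bad}
(t+j)!\,[\psi]\ge e^{\delta t/2}\|\psi\|.
\end{equation}
Let $\mathcal B$ be the span of these vectors $\psi$. It is graded, and
$\dim\mathcal B\ge(\kappa t)^d/d!$.

\emph{Step 2: a second norm.}
Put $\eps=\delta/100$. Let $C_1=3C_0+C$, with $C$ as in Proposition
\ref{prop:move}(c), and choose $w$ by Lemma \ref{lem:sharp}. Choose
$C_2\ge3$ so that the lifts of $V_{3t}$ in Lemma \ref{lem:crude} have
degree at most $C_2t$. Fix $L\ge1/\eps$ large enough for Lemmas
\ref{lem:sharp} and \ref{lem:div}. Then fix $\kappa$ so small that Step 1
applies and $L^\kappa\le e^\eps$.

Restrict $\|\cdot\|_L$ to degrees at most $C_2t$, and take the quotient
norm on $V_{3t}$. By John's theorem, this agrees up to a power of $t$ with
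a Hermitian norm $\|\cdot\|_*$. By Lemma \ref{lem:crude},
\begin{equation}\label{eq:rough}
\|v\|_*\le(CL)^{Ct}\|v\|\qquad(v\in V_{3t}).
\end{equation}

Let $\Delta$ be the geometric mean of the singular values of $\|\cdot\|_*$
relative to $\|\cdot\|$ on $\mathcal B$. Suppose $v\in\mathcal B$ has top
component $\psi$. Then Lemma \ref{lem:div} and \eqref{eq:bad} give
$\|v\|_*\ge L^te^{\delta t/3}\|\psi\|$. A Gram determinant is the product
of the Gram determinants of the successive quotients of a filtration.
Therefore
\begin{equation}\label{eq:Delta}
\Delta\ge L^te^{\delta t/3}.
\end{equation}

\emph{Step 3: most vectors have small lifts.}
Put $R=(1+\kappa)t$ and form $\bH$ along this sequence. Apply Proposition
\ref{prop:move} with $\Xi=\{\rho\le1\}$ and with $\eta$ small compared to
all the previous choices. Write a unit vector $v\in E(\Xi)\bH$ as
$\sum B_qu_q$. Lift each $u_q$ by Lemma \ref{lem:crude}, and apply $B_q$
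in $\F$.

During a block with data $(p,s,r)$, the $K$-types have size at most $R'$.
The degree is at most $C_0\eta R+CrR\le C_1R'$. So Lemma \ref{lem:sharp}
applies, and in (iv) of \S5.2 we may take $2b+1=(1+2\eps)L$. Thus $v$ is
represented by vectors $v_R\in V_{(1+C\eta)R}$ for which
\[
\|v_R\|_*\le R^{O(1)}\bigl((1+2\eps)L\bigr)^{(1+\eta)^2R}
(CL)^{C_0\eta R}\le L^te^{\delta t/5}.
\]

Diagonalize $\|\cdot\|_*$ relative to $\|\cdot\|$ on $V_{(1+C\eta)R}$. Let
$\mathcal G$ be the span of the singular vectors with singular value at
most $L^te^{\delta t/4}$. The distance from $v_R$ to $\mathcal G$ tends to
$0$. So on $\bH$, the projection onto $\mathcal G$ dominates $E(\Xi)$. By
Proposition \ref{prop:weyl} and \eqref{eq:dim}, the codimension of
$\mathcal G$ is at most $C\eta t^d$ along the ultrafilter.

By the minimax principle, at most $C\eta t^d$ singular values on
$\mathcal B$ exceed $L^te^{\delta t/4}$. We bound those by
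\eqref{eq:rough}, and get
\[
\Delta\le L^te^{\delta t/4}(CL)^{C\eta\kappa^{-d}t}.
\]
The constants do not depend on $\eta$. For small $\eta$ this contradicts
\eqref{eq:Delta}. The lower bound is proved.

\subsection{The upper bound}
We begin with an estimate in $\cH$. For $I=(i_1,\dots,i_j)$, let $z_I$ and
$a_I$ denote the corresponding products.

\begin{lem}\label{lem:row}
Given $\eta>0$, fix $j$ sufficiently large. Then for large $R$ and all
$v\in V^t\cap V(R)$,
\[
\sum_I\|a_I^*v\|^2\le(1+\eta)^{2j}(R^2/2)^j\|v\|^2 .
\]
\end{lem}

\begin{proof}
Let $p\in\p$ be a unit vector, and let $a_p$ be multiplication by $z_p$.
For any monic polynomial $Q$ of degree $j$, the vector $(a_p^*)^jv$ is the
component of $Q(Z_p)v$ in $V^{t-j}$. In computing $Q(Z_p)v$ we may replace
$Z_p$ by a compression of norm at most $R+Cj$. Taking for $Q$ the monic
Chebyshev polynomial of the corresponding interval gives
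\[
\|(a_p^*)^jv\|\le2\bigl((R+Cj)/2\bigr)^j\|v\|.
\]

The polynomials of degree $j$ modulo $z\cdot z$ form an irreducible
$O(n)$-module. So for null vectors $z$ and $z'$ we have
\[
\sum_Iz_I\overline{z'_I}=c_j\int_{|p|=1}z_p^j\,\overline{z'_p}^{\,j}\,dp
\]
for some constant $c_j$. The maximum of $|z_p|^2$ over $p$ is $|z|^2/2$.
Setting $z'=z$ therefore shows that $c_j^{1/j}\to2$. Since
$\sum a_i^2=0$, we get
$\sum_I\|a_I^*v\|^2=c_j\int\|(a_p^*)^jv\|^2dp$, and the lemma follows.
\end{proof}

Fix a small $\eta$ and take $h$ from Lemma \ref{lem:psh}(b). Give $\F$ the
norm $|f|_h^2=\int|f|^2e^{-2h}$, with respect to Lebesgue measure on
$\p_\C$. Let $\F^t$ be the degree $t$ part, and let $\lambda(t)$ be the
norm of $\gr q:\F^t\to V^t$.

\begin{lem}\label{lem:lambda}
We have $\limsup\lambda(t)^{1/t}\le1+4\eta$.
\end{lem}

\begin{proof}
Fix $j$ as in Lemma \ref{lem:row}. It suffices to test $\gr q$ on an
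isotypic vector $f\in\F^t$, say with $\Omega f=R^2f$. By Corollary
\ref{cor:half} we may assume $R\ge t/C_0$, since otherwise the image is
$0$.

Let $\mathbf P$ be the orthogonal projection onto holomorphic functions.
For $y\in\kk$, let $\zeta_y$ be the corresponding holomorphic vector
field. Integration by parts gives Tuynman's formula
$\zeta_yf=\mathbf P(2(\zeta_yh)f)$. Summing over an orthonormal basis of
$\kk$, and allowing for the action of $\kk$ on $W$, we get
\[
(R-C)^2|f|_h^2\le\int|\nabla h|^2|f|^2e^{-2h}
\le2(1+\eta)^2\int|z|^2|f|^2e^{-2h}.
\]

H\"ormander's $L^2$ estimate \cite[Ch.~VIII]{De} and radial integration
give
\[
|(1-\mathbf P)(\bar z_If)|_h^2
\le C\int(1+|z|)^{2j-1}|f|^2e^{-2h}\le Ct^{2j-1}|f|_h^2,
\]
where $C$ depends on $j$ and $\eta$. Put
$Sf=\sum_Iz_I\mathbf P(\bar z_If)$. The operator $S$ preserves degrees and
$K$-types. By Jensen's inequality and the last two estimates, for large
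$t$,
\[
\langle Sf,f\rangle\ge\int|z|^{2j}|f|^2e^{-2h}-Ct^{2j-1}|f|_h^2
\ge(1+2\eta)^{-2j}(R^2/2)^j|f|_h^2 .
\]
This holds on the whole isotypic component of $\F^t$.

Put $f_I=\mathbf P(\bar z_IS^{-1}f)\in\F^{t-j}$. Then $f=\sum z_If_I$, and
\[
\sum_I|f_I|_h^2=\langle S^{-1}f,f\rangle
\le(1+2\eta)^{2j}(R^2/2)^{-j}|f|_h^2 .
\]
Let $v$ and $v_I$ be the images of $f$ and $f_I$ in $\gr V$. Then
$\|v\|^2=\sum\langle v_I,a_I^*v\rangle$. The Cauchy--Schwarz inequality
and Lemma \ref{lem:row} give $\lambda(t)\le(1+4\eta)^j\lambda(t-j)$ for
large $t$.
\end{proof}

Now choose $\phi_t\in V^t$ with $[\phi_t]\le1$ and with $\|\phi_t\|$ as
large as possible. By \eqref{eq:CH}, $\sum\phi_t$ lies in $\Gamma_1$. So
it is a section of a coherent sheaf on the balanced Stein domain
$\{h<1-\eta\}$. By Cartan's Theorem B, it lifts to a $W$-valued
holomorphic function on this domain.

The homogeneous components $f_t$ of this function lift the $\phi_t$, and
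they are uniformly bounded on $\{h\le1-2\eta\}$. Radial integration gives
$|f_t|_h\le t^C(1-2\eta)^{-t}\,t!$ for large $t$. By Lemma
\ref{lem:lambda},
\[
\limsup\,(\|\phi_t\|/t!)^{1/t}\le\frac{1+4\eta}{1-2\eta}.
\]
Letting $\eta\to0$ proves the upper bound in \eqref{eq:main}.

\subsection{The Hilbert space}
Let $\phi=\sum\phi_t\in\cH$. By \eqref{eq:main}, we have
$[\phi_t]\le Ce^{\eps t}\|\phi\|/t!$. So the series converges in every
$\Gamma_r$, and its sum determines each $\phi_t$. Since $\eps$ is
arbitrary, summing gives $|\sigma\phi|\le C\|\phi\|e^{(1+\eps)\nu}$.

Conversely, suppose a holomorphic section satisfies
$\sigma\phi=O(e^{(1-\eps)\nu})$. Cauchy's estimate on
$\{\nu\le t/(1-\eps)\}$ gives $t!\,[\phi_t]\le t^C(1-\eps)^t$ for large
$t$. By \eqref{eq:main}, the norms $\|\phi_t\|$ then decrease
geometrically, so the section lies in $\cH$. This completes the proof of
Theorem \ref{thm:A}.\qed

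\section{Orbit covers}

\subsection{Proof of Theorem \ref{thm:B}}
Let $G$ be complex and regard it as a real group. Then $\p_\C$ is a copy
of the complex Lie algebra of $G$, and $(\g,K)$-modules are Harish-Chandra
bimodules. The function $\nu$ is a fixed multiple of Kronheimer's
potential on the nilpotent orbits of $G$.

A noncommutative model $\E$ of $R(\M)$ is a Harish-Chandra bimodule of
finite length. It has a good filtration over $\frac12\mathbb N$ with
$\gr\E=R(\M)$; see \cite[\S3.1]{Br2}. This filtration is reduced, since
$R(\M)$ is finite and torsion-free over the ring of the orbit closure $Y$.

Suppose $\E$ is the canonical model. Then the kernel $I$ of the map from
the enveloping algebra to $\E$ is a maximal ideal. The category of
Harish-Chandra bimodules killed by $I$ on both sides is equivalent to the
category of representations of a finite group \cite{LMBM,MBM}. Its simple
objects are unitary by \cite[Theorem 1.1]{DMB}. So $\E$ has an invariant
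inner product.

The variety $\operatorname{Spec}R(\M)$ is normal and finite over $Y$, and
the complement of $\M$ in it has codimension at least $2$. Hence
$\Gamma_r$ is the space of holomorphic functions on $\M\cap\{\nu<r\}$. By
\eqref{eq:CH}, we may replace $[\phi]$ in Theorem \ref{thm:A} by the
supremum of $|\phi|$ over $\M\cap\{\nu\le1\}$. The argument of \S6.3 then
shows that the completion of $\E$ consists of holomorphic functions on
$\M$, that it has the stated growth properties, and that point evaluations
are continuous.

We have $\mathcal K_t(z,z)^{1/2}=\sup|\phi(z)|/\|\phi\|$, the supremum
being over $\phi$ of degree $t$. The lower bound in \eqref{eq:main} gives
\begin{equation}\label{eq:Kup}
t!\,\mathcal K_t(z,z)^{1/2}\le Ce^{\eps t}\nu(z)^t .
\end{equation}
For the opposite inequality, let $\nu(z)=1$ and take $P$ from Lemma
\ref{lem:psh}(a). Write an integer $t$ as $kl+j$ with $0\le j<l$, and put
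\[
\phi=\langle P(\cdot),P(z)\rangle^k\,\langle\,\cdot\,,z\rangle^j .
\]
Then $|\phi(z)|\ge c_\delta(1-C\delta)^t[\phi]$. Together with the upper
bound in \eqref{eq:main}, this proves \eqref{eq:kernel}.

Finally, summing \eqref{eq:Kup} bounds $\mathcal K(z,z)$ above, and the
single term $t=\lfloor\nu(z)\rfloor$ bounds it below. This gives
$\log\mathcal K(z,z)\sim2\nu(z)$.\qed

\subsection{An example and two remarks}

\begin{example}
Let $G=SL(2,\C)$ and $\M=\C^2\setminus0$, with coordinates $\zeta,\xi$.
The Dixmier product is the Moyal product. In the normalization of
\cite[\S8.4]{Br2}, $\|\zeta^j\|^2=2^{-j}j!$, and $\zeta^j$ has degree
$j/2$. Hence
\[
\mathcal K_t(z,z)=\frac{2^{2t}(|\zeta|^2+|\xi|^2)^{2t}}{(2t)!}.
\]
Formula \eqref{eq:kernel} returns the flat potential
$\nu=|\zeta|^2+|\xi|^2$. In this case $\mathcal K(z,z)=e^{2\nu(z)}$
exactly.
\end{example}

\begin{remark}
Let $G$ be real, and let $\pi$ be a small-boundary unipotent
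representation. By \cite[\S1]{DMB}, $\pi$ is unitary, and for its Hodge
filtration $\gr V$ is the space of regular sections of an equivariant
vector bundle on a single orbit $\OO_\theta$. This filtration is reduced.
So Theorem \ref{thm:A} realizes $\cH$ in the holomorphic sections of that
bundle, with the weight predicted in \cite{Br1}.
\end{remark}

\begin{remark}
The limit in \eqref{eq:kernel} can be considered for any positive short
star product on a conical symplectic singularity, and hyperk\"ahler cone
metrics are now available in that generality \cite{Od}. We do not know for
which star products the formula remains true. Our proof depends on the
group action and its Casimir relation.
\end{remark}

\end{document}
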